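\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\St}{St}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{A Lefschetz theorem at infinity for Stokes data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a smooth affine variety of dimension at least two, we show that Stokes data, with all their integral structures, are determined by the formal data along the divisor at infinity. This holds over any ring of coefficients and rests on a minimum principle for Stokes multipliers. In dimension at least three we classify the flat bundles whose exponential factors form a smooth Lagrangian along a smooth ample divisor. They correspond to twisted local systems on this Lagrangian, and their Stokes matrices are defined over the same ring as the local system.
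\end{abstract}

\maketitle
\tableofcontents

\section{Statement of the results}

Let $X$ be a connected complex projective manifold of dimension $n\geq2$, let $D=\bigcup_aD_a$ be the support of an effective ample divisor, and set $U=X\smallsetminus D$. A \emph{flat bundle} is an algebraic vector bundle $M$ on $U$ with an integrable connection, with arbitrary singularities along $D$. By the theorem of Kedlaya and Mochizuki \cite{Ked,Moc1}, any flat bundle on a smooth connected affine variety of dimension $n$ can be put in this setting in such a way that $D$ has simple normal crossings and $M$ is good. Then $M$ defines a Stokes-filtered local system $L$ on the boundary $\varpi:\partial\wt X\to D$ of the real blow-up, and this, together with the monodromy on $U$, determines $M$ (cf.\ \cite{Moc2,Sab1}).

The formalization of $M$ along $D_a$ retains the object $\gr_aL$ on $\varpi^{-1}(D_a)$, obtained by grading $L$ with respect to the polar parts along $D_a$ (see Section~\ref{s:formal}). We call the $\gr_aL$, with the identifications $\gr_b\gr_aL=\gr_a\gr_bL$, the \emph{formal data} of $L$. On a curve they reduce to the formal monodromy, and the Stokes matrices are additional parameters. We show that there are no such parameters when $n\geq2$.

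We allow $L$ to have coefficients in any ring. A \emph{Stokes subgroup} of $L$ is a locally constant subsheaf of abelian groups which, at every point, is compatible with some splitting of the Stokes filtration. This notion covers lattices and graphs of morphisms. A \emph{formal subgroup} is a family of Stokes subgroups $P_a\subset\gr_aL$ such that $\gr_bP_a=\gr_aP_b$ above $D_a\cap D_b$.

\begin{theorem}\label{t:main}
Assume that $D$ has simple normal crossings. For any good Stokes-filtered local system $L$ on $\partial\wt X$, over any ring, the map $P\mapsto(\gr_aP)_a$ is a bijection from Stokes subgroups to formal subgroups.
\end{theorem}

If $L$ has complex coefficients and $A\subset\CC$ is a subring, an \emph{$A$-form} is a Stokes (resp.\ formal) subgroup whose graded pieces are $A$-lattices.

\begin{corollary}\label{c:main}
Fix a good system of exponential factors.
\begin{enumerate}
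\item Over any ring, the functor which sends $L$ to its formal data is fully faithful.
\item Every $A$-form of the formal data of a good flat bundle $M$ comes from a unique $A$-form of $L$. The monodromy of $M$ on $U$ and all its Stokes matrices are then defined over $A$.
\end{enumerate}
\end{corollary}

In particular, the irregularity complex $\Irr_DM=R\varpi_*(L/L_{\leq0})[-1]$ of Mebkhout (cf.\ \cite[Prop.\,3.1]{Sab2}) is determined by the formal data along $D$. Teyssier's question on the formal nature of this complex, studied in \cite{Sab2}, was our starting point. One has to formalize along all of $D$, and not along a single stratum (Remark~\ref{r:stratum}).

Theorem~\ref{t:main} has a de~Rham counterpart, which is an easy consequence of Grothendieck's Lefschetz theorems, and which says nothing about integral structures. Let $\wh X$ be the formal completion along $D$. A \emph{formal flat bundle} is a module $\wh E(*D)$, with $\wh E$ coherent over $\cO_{\wh X}$, endowed with an integrable connection. Neither goodness nor normal crossings are assumed here.

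\begin{proposition}\label{p:dR}
Formalization along $D$ is a fully faithful functor from flat bundles to formal flat bundles. It is an equivalence if $n\geq3$.
\end{proposition}

These results lead to a complete classification for a natural class of irregular types with turning points. Assume that $D$ is smooth, and fix integers $e,k\geq1$. We use local ramified coordinates $(t,x)$, where $t^e$ is an equation of $D$. Let $\Phi$ be a locally constant family of finite sets of polar parts $\varphi=a(x)t^{-k}+\cdots$, stable under the action of $\mu_e$ and defined along a dense Zariski open set $D^\circ\subset D$, which we shrink when needed. We call $\Phi$ \emph{smooth} if, near every $x_o\in D$, it consists of the polar parts of $t^{-k}f$, where $f(t,x)$ runs through the critical values in $y$ of finitely many holomorphic germs $F_\nu(t,x,y)$ at $(0,x_o,0)$ such that
\begin{enumerate}
\item[(a)] $F_\nu(0,x_o,\cdot)$ has an isolated critical point at $0$;
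\item[(b)] the functions $\partial_{y_i}F_\nu(0,x,y)$ have independent differentials;
\item[(c)] the vectors $(F_\nu,\partial_xF_\nu)(0,x_o,0)$ are pairwise distinct.
\end{enumerate}
Let $N^\times$ be the normal bundle of $D$ minus its zero section. The closure of the graphs of the forms $d(at^{-k})$ is then a smooth Lagrangian $\Lambda\subset T^*N^\times$, finite over $N^\times$. Conversely, if the $\varphi$ have no lower order terms, these two properties of $\Lambda$ imply that $\Phi$ is smooth, since Legendrian manifolds have generating families \cite{AGV}. For example, every smooth Legendrian subvariety of $\mathbb P^{2n-1}$ defines a smooth $\Phi$ on $U=\CC^n$, with $k=2$, by a general Lagrangian projection.

A \emph{twisted local system} on $\Lambda$ is a finite rank complex local system on a dense Zariski open set whose monodromy around each irreducible hypersurface is $(-1)^{r-1}$, where $r$ is the ramification index of $\Lambda\to N^\times$ along this hypersurface. If the exponential factors of $M$ at the general point of $D$ belong to $\Phi$, its formal monodromy $\gr L$ is a local system $V(M)$ on the part of $\Lambda$ above $D^\circ$.

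\begin{theorem}\label{t:spectral}
Assume that $D$ and $\Phi$ are smooth.
\begin{enumerate}
\item The functor $V$ is fully faithful from flat bundles on $U$ with exponential factors in $\Phi$ to twisted local systems on $\Lambda$. It is an equivalence if $n\geq3$.
\item If $V(M)$ is defined over a subring $A\subset\CC$, so are the monodromy of $M$ and its Stokes matrices at every point of $D^\circ$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:sc}
Assume moreover that $n\geq3$ and that $\Lambda$ is connected and simply connected. There is a nonzero flat bundle with exponential factors in $\Phi$ if and only if the ramification divisor of $\Lambda\to N^\times$ is divisible by $2$ in $\mathrm{Pic}\,\Lambda$. In that case all of them are sums of copies of a single one, whose Stokes matrices have integer entries.
\end{corollary}

\subsubsection*{Earlier work}
Teyssier studied the Stokes structures with given formal data at a point of $D$, and their restriction to curves \cite{Tey1,Tey2}. Moduli of Stokes data in any dimension are constructed by Porta and Teyssier \cite{PT}, and restriction to the formal boundary is studied by Pantev and To\"en \cite{PaT}. For $n\geq3$, Theorem~\ref{t:spectral} identifies the points of the moduli space for a smooth $\Phi$ with those of a twisted character variety. Its local part (Lemma~\ref{l:codim1}) adapts the theory of simple modules along smooth Lagrangians \cite{Kas,DS}. Globally it is in the spirit of Kontsevich's conjectures \cite{Kon} and of the results of Losev and Yu for nilpotent orbits \cite{LY}, but we prescribe the Lagrangian only at infinity. Constraints on Stokes matrices at a single turning point are classical (cf.\ e.g.\ \cite{CDG}). Ordering Stokes multipliers by their mass is borrowed from spectral networks \cite{GMN}. The new point is that positivity forbids the mass to have a local minimum.

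\section{Formal data and Stokes multipliers}\label{s:formal}

In this section and the next, $X$ is any complex manifold and $D$ has simple normal crossings, with finitely many components. We fix rational weights $d_a>0$.

\subsection{Notation}
At $\theta\in\partial\wt X$, the exponential factors form a finite set of ramified polar parts. As in \cite{Moc1}, goodness implies that every nonzero difference $\varphi-\psi$ is the product of a unit and a monomial $\prod z_a^{-m_a}$, with $m_a\in\mathbb Q_{\geq0}$ not all zero, and that the multi-orders $(m_a)$ which occur are \emph{totally ordered}. We set $\ord_a(\varphi-\psi)=m_a$. We write $\psi<_\theta\varphi$ if the leading term of $\psi-\varphi$ has negative real part at $\theta$.

A \emph{splitting} at $\theta$ is a decomposition $L_\theta=\bigoplus L_\varphi$ such that $L_{\leq\varphi,\theta}=\bigoplus_{\psi\leq_\theta\varphi}L_\psi$. By the definition of a Stokes-filtered local system, splittings exist and induce splittings at nearby points. A subgroup $P$ is compatible with the splitting if $P_\theta=\bigoplus(P_\theta\cap L_\varphi)$.

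\subsection{Partial gradings}\label{ss:partial}
Let $\kappa\geq0$. On $\varpi^{-1}(D_a)$, the relation $\ord_a(\varphi-\psi)\leq\kappa d_a$ divides the exponential factors into \emph{$(a,\kappa)$-classes}. For $\varphi,\psi$ in distinct classes, the leading term of $\varphi-\psi$ depends only on these classes. The classes are therefore partially ordered, and we set
\[
\gr_a^\kappa L=\bigoplus_iL_{\leq i}/L_{<i},\qquad \gr_a=\gr_a^0 .
\]
The piece with index $i$ has a Stokes filtration indexed by the elements of $i$. Splittings and Stokes subgroups of $\gr^\kappa_aL$ are understood piece by piece. A Stokes subgroup $P$ induces a Stokes subgroup $\gr_a^\kappa P$. At a given point, of any two such partitions one refines the other. Hence successive gradings commute, and amount to grading by the finest partition.

If $L$ comes from a good meromorphic flat bundle, $\gr_aL$ depends functorially on the formalization along $D_a$, compatibly with further gradings (cf.\ \cite[Chap.\,3]{Moc1} and \cite{Moc2}).

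\begin{remark}\label{r:stratum}
Formalizing along a stratum loses more. Let $M_0$ be a rank two connection in the variable $x$, with exponential factors $\pm1/x$, trivial formal monodromy and Stokes multipliers $u,v$. Its monodromy $T$ satisfies $\det(T-1)=-uv$. Twist it by $e^{1/xy}$, on $\CC^2$ with $D=\{xy=0\}$. Above the origin, $L/L_{\leq0}$ is the restriction of $L$ to a closed annulus around a circle $\arg x+\arg y=\mathrm{const}$. The cohomology of $\Irr_D$ at the origin thus consists of $\ker(T-1)$ and $\mathrm{coker}(T-1)$. It depends on $uv$, whereas the formalization at the origin does not. So \cite[Th.\,1.2]{Sab2}, which we do not use, cannot hold as stated.
\end{remark}

\subsection{One level}\label{ss:one}
The \emph{critical values} are $0$ and the numbers $\ord_a(\varphi-\psi)/d_a$. There are finitely many. Fix two consecutive ones $\kappa'<\kappa$ and a component $D_a$, and set
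\[
L_a=\gr_a^\kappa L,\qquad G_a=\gr_a^{\kappa'}L=\textstyle\bigoplus_iG_i,\qquad q=\kappa d_a .
\]
A \emph{pair} $(i,j)$ consists of two distinct $(a,\kappa')$-classes in the same $(a,\kappa)$-class. Its difference $\varphi_i-\varphi_j$ has order $q$ along $D_a$. Let $\alpha_{ij}(\theta)\in S^1$ be its limit phase. The circle group acts on $\varpi^{-1}(D_a)$ by rotation around $D_a$. We call its orbits \emph{circles}, including those above the crossing points. Along a circle, every $\alpha_{ij}$ turns with speed $-q$. Arcs are taken in the universal covering of a circle.

The isomorphisms $s:G_a\to L_a$ which split the filtration by the $(a,\kappa')$-classes form a torsor under the sheaf of groups $\cU$ with stalks
\[
\cU_\theta=1+\textstyle\bigoplus_{i<_\theta j}\Hom(G_j,G_i),
\]
the sum being over pairs. Let $Q=\bigoplus Q_i$ be a Stokes subgroup of $G_a$, and let $\cU_Q\subset\cU$ be the subsheaf of elements whose entries all preserve $Q$. A \emph{lift} of $Q$ is a Stokes subgroup $P\subset L_a$ with $\gr_a^{\kappa'}P=Q$. Composing $s$ with a splitting of $G_a$ gives a splitting of $L_a$, and all splittings arise in this way. So a lift is a subsheaf which is locally of the form $s(Q)$. Equivalently, it is a reduction of the torsor to $\cU_Q$.

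A \emph{wall} is a triple $w=(\theta,i,j)$ with $\alpha_{ij}(\theta)=-1$, and $\theta$ is then called \emph{singular}. If $\theta$ is not singular, any torsor under $\cU$ or $\cU_Q$ has exactly one section on the closed arc $I_\theta$ of length $\pi/q$ centered at $\theta$ (Lemma~\ref{l:arc}). This defines a canonical splitting $s_\theta$. By uniqueness, it is locally constant on the set of nonsingular points of $\varpi^{-1}(D_a)$.

If $\theta$ is singular, let $\theta^\pm$ be close to $\theta$, on either side of it on its circle, and set $\St_\theta=s_{\theta^-}^{-1}s_{\theta^+}$. This is a section of $\cU$ on the interior of $I_\theta$. Its off-diagonal entries are therefore indexed by the walls $w=(\theta,i,j)$. They are the \emph{Stokes multipliers} $\sigma(w):G_j\to G_i$.

On a nearby circle, each wall $(\theta,i,j)$ moves to a single wall, whose multiplier we denote by $\sigma'_{ij}$. Since $s_{\theta^\pm}$ is locally constant, $\St_\theta$ is the ordered product of the factors $\St_{\theta'}$ of the nearby circle with $\theta'$ close to $\theta$. This gives the wall-crossing formula
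\begin{equation}\label{e:wall}
\sigma(\theta,i,j)=\sigma'_{ij}+\sum\sigma'_{ii_1}\sigma'_{i_1i_2}\cdots\sigma'_{i_lj},
\end{equation}
where the sum is over certain chains with $l\geq1$, each link of which is a wall at $\theta$.

\begin{lemma}\label{l:lift}
On a given circle, $Q$ has at most one lift. It has one if and only if all the Stokes multipliers of this circle preserve $Q$. If this holds for one circle, then $Q$ has a lift on all of $\varpi^{-1}(D_a)$.
\end{lemma}

\begin{proof}
If $P$ is a lift, the corresponding $\cU_Q$-torsor has a section on $I_\theta$, which must be $s_\theta$. Hence $P=s_\theta(Q)$, and each $\St_\theta$ preserves $Q$. Conversely, if the $\St_\theta$ preserve $Q$, the subgroups $s_\theta(Q)$ glue.

By \eqref{e:wall}, if the multipliers of a nearby circle preserve $Q$, so do those of the given circle. The converse follows from \eqref{e:wall} by induction on the maximal length of a chain from $i$ to $j$. The condition is thus locally constant on the space of circles, which is connected.
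\end{proof}

The first two assertions also apply to any partial grading of $L$. Using uniqueness for every branch through $x$ and for every critical value, we obtain the following.

\begin{corollary}\label{c:unique}
On a fibre $\varpi^{-1}(x)$, a Stokes subgroup of a partial grading of $L$ is determined by the subgroup that it induces in the total grading.\qed
\end{corollary}

\section{Proof of Theorem \ref{t:main}}

\subsection{The minimum principle}
We keep the notation of \S\ref{ss:one}. Let $C\subset D_a$ be a smooth compact curve, and let $C^\circ$ be the complement of a finite set, lying in the smooth part of $D$. Here $L$ and $Q$ need only be defined above $C^\circ$. Locally, $\varphi_i-\varphi_j=c_{ij}z_a^{-q}+\cdots$. The walls above $C^\circ$ form a finite covering $W\to C^\circ$. A \emph{mass} is a function $m$ on $W$ which is locally of the form $|c_{ij}|e^{h}$, where $h$ is a smooth strictly superharmonic function on an open set of $C^\circ$, the same for all walls. In particular, $m$ has no local minimum.

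\begin{proposition}\label{p:min}
Assume that there is a mass $m$ such that, at each end of $W$, either $m\to\infty$ or the multipliers near this end preserve $Q$. Then all the multipliers on $W$ preserve $Q$.
\end{proposition}

\begin{proof}
Let $B\subset W$ be the set of walls whose multiplier does not preserve $Q$, and assume that it is not empty. By hypothesis, $m$ attains its minimum on the closure $\overline B$, say at $w=(\theta,i,j)$.

Consider a chain in \eqref{e:wall}. The numbers $c_{ii_1},\dots,c_{i_lj}$ have the same argument, and their sum is $c_{ij}$. Each link therefore has mass strictly less than $m(w)$, so it lies outside $\overline B$. Hence $\sigma(w')-\sigma(w)$ preserves $Q$ for all $w'$ in a neighbourhood of $w$. This neighbourhood meets $B$, so it is contained in $B$. Then $w$ is a local minimum of $m$ on $W$, a contradiction.
\end{proof}

\subsection{Crossing points}
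A \emph{family of depth $\kappa$} consists of Stokes subgroups $P_a\subset\gr_a^\kappa L$ such that $\gr_b^\kappa P_a=\gr_a^\kappa P_b$ above $D_a\cap D_b$. Families of depth $0$ are the formal subgroups. For the largest critical value, they are the Stokes subgroups of $L$.

\begin{lemma}\label{l:corner}
Let $(Q_a)$ be a family of depth $\kappa'$, and let $x\in D_a\cap D_b$. Call a pair $(i,j)$ for $D_a$ \emph{small} if $\ord_b(\varphi_i-\varphi_j)<\kappa d_b$. Above a neighbourhood of $x$ in $D_a$, the multipliers of the small pairs preserve $Q_a$.
\end{lemma}

\begin{proof}
We can assume that there is a small pair. A difference with $\ord_a<\kappa d_a$ has smaller multi-order than this pair, so it has $\ord_b<\kappa d_b$. Thus the $(a,\kappa')$-classes refine the $(b,\kappa')$-classes. The compatibility condition then reads $\gr_a^{\kappa'}Q_b=Q_a$ on $\varpi^{-1}(x)$.

On $\varpi^{-1}(x)$, consider $K=\gr_b^{\kappa'}L_a=\gr_a^\kappa G_b$. We have $\gr_a^{\kappa'}K=G_a$, and the pairs of $K$ are the small pairs. Its Stokes subgroup $\gr_a^\kappa Q_b$ lifts $Q_a$. By Lemma~\ref{l:lift}, the multipliers of $K$ preserve $Q_a$. A splitting $s$ of $L_a$ on an arc induces one of $K$ on that arc, so the canonical splittings correspond. The multipliers of $K$ are therefore those of $L_a$ for the small pairs. This proves the assertion on the circles above $x$.

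A chain cannot leave a $(b,\kappa')$-class and come back to it, since these classes are partially ordered. So for a small pair, \eqref{e:wall} involves only small pairs. Induction on the length of chains gives the assertion on nearby circles.
\end{proof}

\subsection{Induction on the depth}
Set $H=\sum d_bD_b$. We call $D_a$ \emph{positive} if it contains a smooth connected compact curve $C$ with $H\cdot C>0$, which meets the other components transversally and avoids the triple intersections.

\begin{proposition}\label{p:step}
Let $\kappa'<\kappa$ be consecutive critical values. Assume that every $D_a$ along which some difference has order exactly $\kappa d_a$ is positive. Then every family $(Q_a)$ of depth $\kappa'$ is induced by a unique family of depth $\kappa$.
\end{proposition}

\begin{proof}
Uniqueness follows from Lemma~\ref{l:lift}. Let us show that $Q_a$ has a lift $P_a$. If there are no pairs for $D_a$, then $L_a=G_a$ and there is nothing to prove. Otherwise let $C$ be as above, and set $C^\circ=C\smallsetminus\bigcup_{b\neq a}D_b$.

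For a small rational $\delta>0$, the $\mathbb Q$-divisor $H'=H-\delta\sum_{b\neq a}D_b$ has positive degree on $C$. Choose a metric of positive curvature on $\cO(H')|_C$. Write the canonical section of $\cO(H')$ locally as $z_a^{d_a}\varepsilon$, and set
\[
m=|c_{ij}|\,\|\varepsilon\|^\kappa .
\]
Since $q=\kappa d_a$, this does not depend on $z_a$. It is a mass, because $\log\|\varepsilon\|$ is strictly superharmonic on $C^\circ$. Near a point of $C\cap D_b$, it is comparable to
\[
|z_b|^{\kappa(d_b-\delta)-\ord_b(\varphi_i-\varphi_j)} .
\]
So $m\to\infty$ unless the pair is small, in which case Lemma~\ref{l:corner} applies. Proposition~\ref{p:min} and Lemma~\ref{l:lift} now give $P_a$.

Above a point of $D_a\cap D_b$, the Stokes subgroups $\gr_b^\kappa P_a$ and $\gr_a^\kappa P_b$ induce the same subgroup in the total grading, because $Q_a$ and $Q_b$ do. They are equal by Corollary~\ref{c:unique}.
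\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
Choose the weights so that $H$ is ample. Since $n\geq2$, every $D_a$ is positive by Bertini's theorem. Apply Proposition~\ref{p:step} to the successive critical values.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:main}]
(1) The graph of a morphism $f:L\to L'$ is a Stokes subgroup of $L\oplus L'$, being the image of $L\oplus0$ under the automorphism $(u,v)\mapsto(u,v+fu)$. In the same way, the graph of a morphism of formal data is a formal subgroup. Let $P$ be the unique Stokes subgroup which induces it. It is a submodule, since the splittings are linear. The projection $P\to L$ is filtered and is bijective on the graded pieces, so it is a filtered isomorphism. Hence $P$ is the graph of a morphism.

(2) Theorem~\ref{t:main} gives the $A$-form, and Lemma~\ref{l:lift} shows that the multipliers of every level preserve its gradings. As $U$ is affine of dimension at least two, $\partial\wt X$ is connected and $\pi_1(\partial\wt X)\to\pi_1(U)$ is onto. The lattice is thus stable under the monodromy on $U$.
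\end{proof}

\section{Proof of Proposition \ref{p:dR}}

Let $H$ be a very ample effective divisor with support $D$. If $E$ is a reflexive coherent sheaf on $X$, then $H^i(X,E(-jH))=0$ for $i\leq1$ and $j\gg0$. Hence $H^0(X,E)=H^0(\wh X,\wh E)$. Applying this to the twists of a reflexive lattice of $\mathcal Hom(M,M')$ proves full faithfulness.

Let $n\geq3$, and let $\wh M=\wh E(*D)$ be a formal flat bundle. Assume first that $\wh E$ is locally free. By the effective Lefschetz theorem \cite[Exp.\,XII, Cor.\,3.4]{SGA2}, it is the completion of a vector bundle on a Zariski neighbourhood of $D$. Extend this bundle to a reflexive sheaf $E$ on $X$. The connection is an $\cO$-linear map from $\wh E$ to a twist of its sheaf of $1$-jets, so it is algebraic by the first paragraph. It remains integrable. Finally $E|_U$ is locally free, being coherent with a connection.

In general, the Fitting ideals of $\wh M$ are stable under derivations, so they are equal to $0$ or $1$. The first nonzero Fitting ideal of $\wh E$ thus contains a power of the ideal of $D$, and comes from an ideal of $\cO_X$. Let $p:X'\to X$ make it invertible, by blowing up smooth centres above $D$. Then $p^*\wh E$ is locally free modulo torsion \cite[5.4.3]{RG}, and $p^{-1}(D)$ is the support of an effective ample divisor. So there is a flat bundle $M'$ on $U$ such that $p^*\wh M\simeq p^*\wh{M'}$. We conclude by applying $p_*$, since $p_*p^*$ changes a coherent formal sheaf only by $D$-torsion.\qed

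\section{Proof of Theorem \ref{t:spectral}}

We work in a chart $(t,x)$ and set $\hbar=t^k$. Along $D^\circ$, the formal flat bundles under consideration are locally of the form $\bigoplus_{\varphi\in\Phi}\mathcal E^\varphi\otimes R_\varphi$, with $R_\varphi$ regular. Their \emph{canonical lattice} $\wh E$ is obtained from the Deligne lattices of the $R_\varphi$, with residues having real parts in $[0,1)$. It is preserved by morphisms. If $\wh M$ comes from a flat bundle, this lattice extends along $D$ as the completion of a reflexive coherent sheaf, by Malgrange's theorem \cite{Mal2}. It is then free outside a subset of codimension two in $D$.

\subsection{Local models}
Let $F=F_\nu$, with $y\in\CC^l$, and let $S=S_\nu$ be the manifold $\{t=0,\ \partial_yF=0\}$. It is finite over $D$, and $(x,\partial_xF)$ is a Lagrangian immersion of $S$ in $T^*D$. The formal Brieskorn lattice
\[
\wh E_F=\Omega^l_y[[t]]\big/(\hbar\, d_y+d_yF\wedge)\,\Omega^{l-1}_y[[t]]
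\]
is free over $\cO_D[[t]]$, of rank the degree of $S\to D$. The module $\wh M_F=\wh E_F[1/t]$ carries the connection induced by $d+d(F/\hbar)$ (cf.\ \cite{Pha}).

Along $D^\circ$, it is the sum of the contributions of nondegenerate critical points. In Morse coordinates we have $F=f(t,x)+\sum z_i^2$, and the contribution is generated by $[dz]$, with connection form $d(f/\hbar)+(kl/2)\,dt/t$. Another Morse chart multiplies $[dz]$ by a horizontal function, hence by a constant. Reducing modulo $t$, we see that this constant is $\pm1$ and records the choice of a square root of the Hessian of $F$. On $S$, the Hessian is the Jacobian of $S\to D$ up to a unit. So $V(\wh M_F)$ is a twisted local system of rank one.

A \emph{local model} is a sum $\bigoplus_\nu\wh M_{F_\nu}\otimes R_\nu$, where each $R_\nu$ is a regular connection in the variable $t$. Its canonical lattice is free. The tensor product of two twisted local systems extends to $S_\nu\times\CC^*$. Hence every twisted local system is, locally on $D$, of the form $V(\wh M)$ for a local model $\wh M$.

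\subsection{The structure in codimension one}

\begin{lemma}\label{l:codim1}
Let $\wh M$ be a local model, or the formalization of a flat bundle with exponential factors in $\Phi$. Near the general point $x_o$ of any hypersurface of $D$, it is isomorphic to a local model centered at $x_o$.
\end{lemma}

\begin{proof}
We can assume that $\wh E$ is free near $x_o$. For $\xi=t\partial_t$ and $\xi=\partial_{x_i}$, the operator $\hbar\nabla_\xi$ preserves $\wh E$ along $D^\circ$, hence everywhere. Modulo $t$ these operators are linear, with joint eigenvalues $(-ka,\partial_xa)$. By~(c), some constant combination $\xi$ separates the indices $\nu$ at $x_o$. Successive approximation in $t$ gives a decomposition $\wh E=\bigoplus\wh E_\nu$ stable under $\hbar\nabla_\xi$. The off-diagonal blocks of the other derivations commute with $\nabla_\xi$. Their leading terms intertwine endomorphisms with disjoint spectra, so these blocks vanish. We can thus assume that there is only one germ $F$.

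Write $x=(x_1,x')$, so that $S\to D$ is given by $x_1=w^r$, and set $p=\partial_{x_1}F$. If $r>1$, the vector $\partial_w$ at $w=0$ is sent to a nonzero vertical vector of $T^*D$. As $S$ is Lagrangian, this vector is a multiple of $dx_1$, so $\partial_wp\neq0$. Let $f_1,\dots,f_r$ be the critical values of $F$, and set
\[
\chi(t,x,p)=\prod_j(p-\partial_{x_1}f_j)=\sum_j\chi_j(t,x)p^j .
\]
The $\chi_j$ are holomorphic. For any $r$, we have $\cO_S=\cO_D[p]/(\chi|_{t=0})$, and the Hamiltonian vector field $\eta=\partial_p\chi\,\partial_{x_1}-\partial_{x_1}\chi\,\partial_p$ restricts on $S$ to a nowhere vanishing multiple of $\partial_w$.

Set $\nabla_1=\nabla_{\partial_{x_1}}$ and $\Pi=\sum\chi_j(\hbar\nabla_1)^j$. Then $\Pi\wh E\subset\hbar\wh E$ along $D^\circ$, hence everywhere. With $p$ acting as $\hbar\nabla_1$, the quotient $\overline E=\wh E/t\wh E$ is an $\cO_S$-module. It is free, being Cohen--Macaulay of full dimension. On $\overline E$ we have $[\Pi/\hbar,g]=\eta(g)$ for $g\in\cO_S$. So $\Pi/\hbar$ is a nonsingular connection in the variable $w$. Over a small polydisc it is surjective, and its kernel is the free $\cO_{x'}$-module on an $\cO_S$-basis of $\overline E$.

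By successive approximation, this basis lifts to an $\cO_{x'}[[t]]$-basis $(v_\alpha)$ of $R=\ker(\Pi|\wh E)$. The elements $(\hbar\nabla_1)^jv_\alpha$ with $j<r$ form a basis of $\wh E$. The same argument applies to $\wh E_F$, where it gives a single generator, with $\Pi$ as its only relation. Consequently
\[
R\simeq\Hom_{\nabla_1}(\wh E_F,\wh E),\qquad \wh E_F\otimes_{\cO_{x'}[[t]]}R\xrightarrow{\ \sim\ }\wh E .
\]

Along $D^\circ$, the derivatives $\partial_{x_1}a_j$ are generically distinct. So $R$ lies in the summand of $\mathcal Hom(\wh E_F,\wh E)$ with exponential factor $0$, on which the connection is logarithmic. It follows that $t\nabla_{\partial_t}$ and the $\nabla_{\partial_{x'}}$ preserve $R$. Thus $R[1/t]$ is a regular connection in $(t,x')$, and it is isomorphic to the pullback of one in $t$. The evaluation map is horizontal, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spectral}(1)]
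By Lemma~\ref{l:codim1}, $V(M)$ is a twisted local system. Let $\wh M$ and $\wh{M'}$ be as in the lemma, on some open set of $D$. A morphism $V(\wh M)\to V(\wh{M'})$ comes from a unique morphism along $D^\circ$, which preserves the canonical lattices. Near the general point of a hypersurface, it is given by morphisms $R_\nu\to R'_\nu$, so it extends there. It then extends across codimension two by Hartogs' theorem, applied to each coefficient in $t$, because a reflexive lattice is locally the kernel of a map between free modules. So $V$ is fully faithful on these objects. GAGA on the thickenings of $D$ and Proposition~\ref{p:dR} give the first assertion.

Now take a twisted local system, and realize it in each chart by a local model. Full faithfulness provides actions of $\mu_e$ and gluing isomorphisms, which satisfy the cocycle condition and preserve the canonical lattices. Taking invariants gives a formal flat bundle with a locally free lattice. It is algebraic by GAGA. If $n\geq3$, it comes from a flat bundle on $U$ by Proposition~\ref{p:dR}.
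\end{proof}

\subsection{Integrality}

\begin{proof}[Proof of Theorem \ref{t:spectral}(2)]
Let $Q\subset V(M)$ be a locally constant $A$-lattice. Along $D^\circ$ there is only one level, with $G=V(M)$. It is enough to lift $Q$ above $D^\circ$, since $\pi_1(\varpi^{-1}D^\circ)\to\pi_1(U)$ is onto.

Cut $X$ by a general complete intersection surface. It meets $D$ along a curve $C$, and Lemma~\ref{l:codim1} holds at the points of $Z=C\smallsetminus D^\circ$. By Lemma~\ref{l:lift}, it suffices to check the hypothesis of Proposition~\ref{p:min} on $C\smallsetminus Z$. The $a_i$ are multivalued sections of the power $k/e$ of the normal bundle, which we endow with a metric of positive curvature. Let $\zeta$ be the canonical section of $\cO_C(Z)$. For $\delta>0$ small,
\[
m=\|a_i-a_j\|\,\|\zeta\|^{-\delta}
\]
is a mass. It tends to infinity at every end where $a_i-a_j$ does not tend to $0$. It remains to show that, near $x_o\in Z$, the multipliers of the pairs with $a_i-a_j\to0$ preserve $Q$. We work in a chart $(t,x)$.

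At $x_o$, each $F_\nu$ unfolds a singularity of type $A_r$. After a change of the coordinates $y$, it has the form $y_1^{r+1}+\sum_{j<r}b_j(t,x)y_1^j+y_2^2+\cdots+y_l^2$. The twisted de~Rham cohomology of this polynomial is a convergent meromorphic flat bundle $M_{F_\nu}$, with formalization $\wh M_{F_\nu}$. Its canonical splittings are dual to the bases of Lefschetz thimbles. By the Picard--Lefschetz formula, its multipliers are integers in the frames defined by $\pm[dz]$ (cf.\ \cite{Pha}).

By Lemma~\ref{l:codim1}, $M$ is formally isomorphic near $x_o$ to $M'=\bigoplus M_{F_\nu}\otimes R_\nu$. Under this isomorphism, $Q$ is given by $A$-lattices in the local systems of the $R_\nu$. So the multipliers of $M'$ preserve $Q$. We claim that $M$ and $M'$ have the same multipliers for the pairs with $a_i-a_j\to0$.

Blow up points above $x_o$ in the surface until $M\oplus M'$ is good \cite{Ked}. Let $D_0$ be the strict transform of $\{t=0\}$, and let $D_b$ ($b\neq0$) be the exceptional curves, along which $t$ vanishes to order $n_b$. Choose a relatively ample divisor $-\sum e_bD_b$. For a small rational $\epsilon>0$, take the weights $d_0=1$ and $d_b=n_b-\epsilon e_b$. Every exceptional curve is then positive.

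By \S\ref{ss:partial}, the graph of the formal isomorphism is a family of depth $0$ for $M\oplus M'$. Along $D_0$, the only positive order of a difference is $k$. Proposition~\ref{p:step} therefore extends this family up to the last critical value $\kappa'<k$. At the point where $D_0$ meets an exceptional curve $D_b$, the condition $a_i-a_j\to0$ means that $\ord_b(\varphi_i-\varphi_j)<kn_b$. For $\epsilon$ small enough, such a pair is small in the sense of Lemma~\ref{l:corner}, with $\kappa=k$. Its multipliers thus preserve the graph, which is the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sc}]
If $V$ and $V'$ are twisted local systems, $\mathcal Hom(V,V')$ extends to $\Lambda$, so it is constant. Hence, if there is a nonzero one, all of them are sums of copies of a single one, of rank one. Its square is trivial, so it is defined over $\mathbb Z$. It comes from a double covering branched along the components of odd multiplicity of the ramification divisor. Such a covering exists exactly when this divisor is divisible by $2$. We conclude by Theorem~\ref{t:spectral}.
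\end{proof}

\appendix
\section{Splittings on an arc}

For vector spaces the next lemma is classical (cf.\ \cite{BJL,Mal1}). We review the proof, because we need it for the sheaf $\cU_Q$ and also above the crossing points. The notation is that of \S\ref{ss:one}.

\begin{lemma}\label{l:arc}
If $\theta$ is not singular, every torsor under $\cU_Q$ has exactly one section on $I_\theta$. This applies in particular to $\cU$, by taking $Q=G_a$.
\end{lemma}

\begin{proof}
For every pair, $\mathrm{Re}\,\alpha_{ij}$ vanishes exactly once on $I_\theta$. It does so at an interior point, where it changes sign. So $\cU_Q$ has no nontrivial section on $I_\theta$, which gives uniqueness.

For existence, we start from the origin $\theta_0$ of the arc. The sheaf is locally constant between the zeros of the $\mathrm{Re}\,\alpha_{ij}$, so it is enough to cross such a zero $\theta_1$. Let $s$ be a section on $[\theta_0,\theta_1)$ and let $s'$ be a section near $\theta_1$. Just before $\theta_1$, write $s'=sg$.

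A relation $i<j$ which holds just before $\theta_1$ holds either on all of $[\theta_0,\theta_1)$ or near $\theta_1$. Each of these two sets of relations is transitive, and so defines a subgroup. Define the height of a relation $i<j$ as the maximal length of a chain from $i$ to $j$. Modulo the entries of greater height, the entries of a given height are central and additive. By induction on the height, $g=g_1g_2$, where $g_1$ is a section of $\cU_Q$ on $[\theta_0,\theta_1)$ and $g_2$ is a section near $\theta_1$. Then $sg_1$ and $s'g_2^{-1}$ glue.
\end{proof}

\end{document}
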